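\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb,enumerate,geometry,hyperref}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\newtheorem*{theoremd}{Theorem D}
\theoremstyle{definition}
\newtheorem{example}{Example}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}^1}
\newcommand{\OO}{\mathscr{O}}
\newcommand{\FF}{\mathscr{F}}
\newcommand{\GG}{\mathscr{G}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\sss}{\mathsf{s}}
\newcommand{\ttt}{\mathsf{t}}
\usepackage{mathrsfs}

\begin{document}
\title[Twistor lines and concurring Poisson structures]{Twistor lines and the local classification of concurring Poisson structures}
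\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the germs of holomorphic and of real-analytic bihamiltonian structures at the points of an open dense set, with no hypothesis on their algebraic type. The invariants are the twistor space of the Kronecker web, the eigenvalues with their Jordan types, and a hypersurface in the twistor space for each eigenvalue which is cut out by a Casimir function. We determine which invariants occur. The classifications of Gelfand--Zakharevich and Turiel are the cases in which these hypersurfaces are fibres or are absent.

The proof rests on a rigidity theorem which also holds at singular points: two pencils of Poisson structures which are Morita equivalent as families over $\PP$ are isomorphic.

As further applications, we identify the singularities of symplectic pencils with one-parameter deformations of Poisson germs, and we give a simultaneous normal form for the cotangent products of two concurring Dirac structures.
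\end{abstract}

\maketitle

\section{Introduction}

\emph{Bihamiltonian structures} are pairs of Poisson structures which can be added. Informally, such a pair is a projective line's worth of symplectic foliations on a single manifold $M$. Precisely, it consists of Poisson bivectors $\pi_0,\pi_1$ for which every member of the \emph{pencil}
\[
\pi_\lambda=\pi_0+\lambda\pi_1
\]
is Poisson. Magri \cite{Magri} recognized such pairs as a source of integrable systems. Frejlich and Mart\'inez Torres \cite{FMT} have extended the notion to Dirac structures, under the name of \emph{concurrence}, and shown that it also accounts for the $P\Omega$-structures of Magri and Morosi \cite{MM}.

For one Poisson or Dirac structure, the local picture at a generic point is given by Darboux's theorem, and there are no invariants besides ranks. Our aim is to find the corresponding picture for a concurring pair.

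At a single point, a pencil is a sum of \emph{Kronecker blocks}, which are degenerate for all $\lambda$, and \emph{Jordan blocks}, which degenerate only at an \emph{eigenvalue} \cite{Thompson}. Near a generic point, three cases are understood.
\begin{itemize}
\item If there are only Jordan blocks, the pencil is \emph{symplectic}, and its normal forms were found by Turiel \cite{T94}.
\item If there are only Kronecker blocks, an analytic pencil is determined by its \emph{Kronecker web} \cite{Zakharevich}, which records its Casimir functions. This is due to Gelfand and Zakharevich \cite{GZ91,GZ93} for one block, and to Turiel \cite{T00} for several.
\item If both kinds occur, Turiel's product theorem \cite{T11} splits an analytic pencil into the two previous types, provided that the eigenvalues satisfy a necessary condition.
\end{itemize}
That condition already fails for the pencil $(z+\lambda)\,\partial_p\wedge\partial_q$ on the dual of the Heisenberg algebra. To our knowledge, no classification was available when it fails. Our main result covers all cases.

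\begin{theorema}
Every holomorphic or real-analytic bihamiltonian manifold has an open dense set of regular points. The germ at a regular point is determined up to isomorphism by:
\begin{enumerate}[i)]
\item the space $Z\to\PP$ of leaves of all the $\pi_\lambda$, with the section defined by the point;
\item the eigenvalues and their Jordan types;
\item a hypersurface in $Z$ for each eigenvalue whose graph is a union of leaves.
\end{enumerate}
The only constraints on these data are those listed in Definition \ref{def:datum}.
\end{theorema}

The hypersurfaces are new functional moduli (Example \ref{ex:hopf}). The proof does not use the three earlier classifications, and so reproves them in the analytic category. It follows a simple principle:

\begin{center}
\fbox{\parbox{0.88\textwidth}{\small To compare two pencils, it is enough to compare them locally in $\lambda$ and up to Morita equivalence. The compactness of $\PP$ then supplies an isomorphism which does not depend on $\lambda$.}}
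\end{center}

For a single Poisson structure Morita equivalence is coarse: all symplectic germs are equivalent. For pencils the opposite is true, at every point, however singular.

\begin{theoremb}
Two germs of holomorphic pencils are isomorphic exactly when they are Morita equivalent as families over $\PP$.
\end{theoremb}

Singular points of symplectic pencils have been described under a nondegeneracy condition by Bolsinov, Konyaev and Matveev \cite{BKM}; see also \cite{GZ93}. Theorem B reduces all of them to the singularity theory of Poisson germs with a parameter.

\begin{theoremc}
Germs of holomorphic symplectic pencils of dimension $2l$, whose only eigenvalue at the base point is $0$, correspond bijectively to pointed one-parameter deformations of $2l$-dimensional Poisson germs whose Pfaffian has order $l$.
\end{theoremc}

Finally we return to Dirac structures, and to the cotangent product $\circledast$ of \cite{FMT}.

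\begin{theoremd}
If two analytic Dirac structures concur weakly, then near each point of an open dense set their rescaled cotangent products are the pullback of one of the pencils of Theorem A.
\end{theoremd}

Twistor spaces and Kodaira's deformation theory were brought into this subject by Gelfand and Zakharevich \cite{GZ91,GZ93}, and our models extend their fibrewise linear construction of Kronecker pencils. The symplectic realizations which we glue are those of \cite{Weinstein,CDW}. Analyticity is essential: Theorem A implies the product theorem, which is false for smooth pencils \cite{T11}.

\section{Pencils and dual pairs}

This section fixes conventions and recalls the tools we need. Manifolds, maps and tensors are holomorphic unless we say otherwise, and representatives of germs are shrunk without comment. We write $\HH_f=\{f,\cdot\}$, and the form $\dd p\wedge\dd q$ corresponds to $\{p,q\}=1$.

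A {\bf family} over an open set $U\subset\PP$ is a submersion $W\to U$. Forms, bivectors and $\dd$ are taken along its fibres $W_\lambda$, and maps of families cover the identity of $U$. Poisson bivectors on a family take values in $\OO(1)$, while symplectic forms and their primitives take values in $\OO(-1)$. If $U\neq\PP$, we trivialize these line bundles.

Since sections of $\OO(1)$ are linear, a {\bf pencil} on $M$ is the same thing as a Poisson structure $\pi$ on the family $M\times\PP$. An {\bf isomorphism} of pencils is a map $M\to M'$ which preserves both $\pi_0$ and $\pi_1$.

We use Kodaira's theorem \cite{Kodaira} in the following form. \emph{Let $\sigma$ be a section of a family $W\to\PP$, whose normal bundle $N$ has $H^1(N)=0$. Then the sections near $\sigma$ form a manifold $\Sigma$, the evaluation map $\mathrm{ev}:\Sigma\times\PP\to W$ is holomorphic, and its differential identifies $T_\sigma\Sigma$ with $H^0(N)$.} Only the germ of $W$ along $\sigma$ matters here, and we shall build such germs by gluing.

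A {\bf dual pair} between Poisson manifolds $M$ and $M'$ is a symplectic manifold $(W,\Omega)$, with a Poisson submersion $\sss:W\to M$ and an anti-Poisson submersion $\ttt:W\to M'$, such that $\ker\sss_*=(\ker\ttt_*)^\Omega$. See \cite{Weinstein,FM}.

\begin{lemma}\label{lem:bisection}
If $\sss$ and $\ttt$ restrict to isomorphisms on a Lagrangian submanifold $C\subset W$, then $\Phi=\ttt\circ(\sss|_C)^{-1}$ is a Poisson map.
\end{lemma}
\begin{proof}
Let $f=\Phi^*f'$ and $g=\Phi^*g'$. The functions $\sss^*f-\ttt^*f'$ and $\sss^*g-\ttt^*g'$ vanish on $C$. Hence so does their bracket, which is $\sss^*\{f,g\}-\ttt^*\{f',g'\}$.
\end{proof}

A {\bf marked realization} of $M$ is a Poisson submersion $\sss:(W,\Omega)\to M$ from a symplectic manifold, together with a Lagrangian section $\iota:M\to W$. The next lemma is classical \cite{CDW}; we need it with a parameter.

\begin{lemma}\label{lem:realization}
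Consider a Poisson structure on the family $M\times U$, where $U\neq\PP$, and work near $\{x\}\times U$.
\begin{enumerate}[a)]
\item There is a family of marked realizations.
\item In any such family, $(\ker\sss_*)^\Omega$ is a foliation complementary to $\iota(M)$. The projection $\ttt_0:W\to M$ along its leaves forms a dual pair with $\sss$.
\item Any two such families are related by a unique germ of isomorphism preserving $\Omega$, $\sss$ and $\iota$.
\end{enumerate}
\end{lemma}
\begin{proof}
a) Choose coordinates on $M$, and let $\varphi_\tau$ be the flow of $\sum\pi_\lambda^{ij}\xi_i\partial_{x_j}$ on $T^*M$. With the appropriate sign for $\omega_{\mathrm{can}}$, the form $\int_0^1\varphi_\tau^*\omega_{\mathrm{can}}\,\dd\tau$ is symplectic near the zero section and makes the bundle projection Poisson \cite{Weinstein,CM,BX}. It is holomorphic in $\lambda$. The zero section is fixed by the flow, so it is Lagrangian.

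b) The distribution is spanned by the fields $\HH_{\sss^*f}$, so it is involutive. If $\HH_{\sss^*f}$ is tangent to the Lagrangian $\iota(M)$ at some point, then $\sss^*\dd f$ vanishes on $\iota(M)$ there, and so $\dd f=0$. This proves complementarity. The functions constant on the leaves are closed under the bracket. Thus $(\sss,\ttt_0)$ is a dual pair between $\pi$ and some Poisson structure on $M$, which equals $\pi$ by Lemma \ref{lem:bisection}.

c) The fibre product $W\times_MW'$ is coisotropic in $W\times\overline{W'}$, where the bar reverses the sign of the form.  Its characteristic foliation is spanned by the fields $(\HH_{\sss^*f},\HH_{\sss'^*f})$. Saturate the isotropic submanifold $(\iota,\iota')(M)$ by this foliation. By b), the result is Lagrangian and projects isomorphically to both factors, so it is the graph of the required map. Any such map intertwines the fields $\HH_{\sss^*f}$ and $\HH_{\sss'^*f}$, which gives uniqueness.
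\end{proof}

\section{Rigidity of pencils}

\begin{definition}
A {\bf Morita equivalence} between germs of pencils $(M,x)$ and $(M',x')$ is a family of symplectic manifolds $(W,\Omega)$ over $\PP$, with a section $\sigma$ and maps $\sss:W\to M$, $\ttt:W\to M'$. We require that $\sss\sigma=x$, that $\ttt\sigma=x'$, and that each $W_\lambda$ be a dual pair between $\pi_\lambda$ and $\pi'_\lambda$.
\end{definition}

\begin{theorem}\label{thm:rigidity}
Two germs of pencils are isomorphic if and only if they are Morita equivalent.
\end{theorem}
\begin{proof}
Given an isomorphism $\Phi$, take marked realizations of $M$ over two discs covering $\PP$, and glue them by Lemma \ref{lem:realization} c). Then set $\ttt=\Phi\ttt_0$ and $\sigma=\iota(x)$.

Conversely, let $N$ be the normal bundle of $\sigma$ in a Morita equivalence. The inverse of $\Omega$ identifies $\ker\sss_*$ with $\ttt^*T^*M'\otimes\OO(-1)$, so there is an exact sequence
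\[
0\longrightarrow T^*_{x'}M'\otimes\OO(-1)\longrightarrow N\stackrel{\sss_*}{\longrightarrow}T_xM\otimes\OO\longrightarrow0 .
\]
The bundle $\OO(-1)$ has no cohomology. Hence $H^1(N)=0$, and $\sss_*:H^0(N)\to T_xM$ is an isomorphism. By symmetry, so is $\ttt_*:H^0(N)\to T_{x'}M'$.

Let $\Sigma$ be Kodaira's manifold of sections. A holomorphic map from $\PP$ to a coordinate chart is constant, so $\sss$ and $\ttt$ are constant along each section. They therefore induce maps
\[
M\stackrel{\bar\sss}{\longleftarrow}\Sigma\stackrel{\bar\ttt}{\longrightarrow}M',
\]
and we have just seen that both are local isomorphisms.

For tangent vectors $u,v$ at a point of $\Sigma$, the expression $(\mathrm{ev}_\lambda^*\Omega)(u,v)$ is a holomorphic section of $\OO(-1)$, and thus vanishes. So $\mathrm{ev}_\lambda(\Sigma)$ is a Lagrangian submanifold of $W_\lambda$ on which $\sss$ and $\ttt$ are isomorphisms. By Lemma \ref{lem:bisection}, the map $\Phi=\bar\ttt\circ\bar\sss^{-1}$ carries $\pi_\lambda$ to $\pi'_\lambda$ for every $\lambda$.
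\end{proof}

This is Theorem B. To use it we need a way of producing Morita equivalences.

Let $2l$ be the maximal rank of $\pi$. Suppose that $\pi$ has rank $2l$ along $\{x\}\times U$, where $U$ is the complement of a finite nonempty set $\Lambda\subset\PP$. Near this curve the symplectic leaves form a foliation. The function $\lambda$ is constant on leaves and injective on the curve, so the local leaf spaces glue to a submersion
\[
c:M\times U\longrightarrow Z .
\]
Here $Z$ is a germ of family over $U$, along the section $c(x,\cdot)$.

\begin{theorem}\label{thm:gluing}
Let $(M,x)$ and $(M',x')$ be as above, with the same set $\Lambda$, and let $\psi:Z\to Z'$ be an isomorphism preserving the sections. Suppose that near each $\mu\in\Lambda$ there is a holomorphic family of Poisson isomorphisms
\[
\phi_\lambda:(M,x,\pi_\lambda)\longrightarrow(M',x',\pi'_\lambda)
\]
such that $c'\phi=\psi c$ for $\lambda\neq\mu$. Then $\psi$ is induced by an isomorphism of pencils.
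\end{theorem}
\begin{proof}
Identify $Z'$ with $Z$ by $\psi$. We construct a Morita equivalence over $U$, and then extend it across $\Lambda$.

\smallskip
\noindent\emph{Step 1. Primitives.} Choose coordinates identifying $(M,x)$ with $(\C^n,0)$. On the open Riemann surface $U$, vector bundles are trivial and their exact sequences split. So there is a holomorphic family of linear maps $w_\lambda:\C^n\to\C^{2l}$ which are isomorphisms on the tangent spaces to the leaves at $x$. Near $\{x\}\times U$, the map $(c,w)$ identifies $M\times U$ with $Z\times\C^{2l}$.

The radial homotopy in $w$ gives a one-form $\alpha$, vanishing at $x$, such that $\dd\alpha$ restricts to the symplectic form of each leaf. Choose $\alpha'$ on $M'\times U$ in the same way.

\smallskip
\noindent\emph{Step 2. A dual pair over $U$.} Let $T^*Z$ be the fibrewise cotangent bundle, with tautological form $\theta_{\mathrm{can}}$. Set
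\[
W_U=(M\times U)\times_Z(M'\times U)\times_ZT^*Z,\qquad\Omega=\dd(\theta_{\mathrm{can}}+\alpha-\alpha').
\]
Let $\sss$ and $\ttt$ be the projections to $M$ and $M'$, and let $\sigma=(x,x',0)$.

Adding an exact form to $\alpha$ or $\alpha'$ does not change $\Omega$. Adding a form which annihilates the leaves changes $\Omega$ by a translation in the fibres of $T^*Z$. For fixed $\lambda$, Darboux's theorem gives local splittings $M=Z_\lambda\times S$ and $M'=Z_\lambda\times S'$, with $S$ and $S'$ symplectic. By the two observations, we may assume that $\alpha$ and $\alpha'$ are pulled back from $S$ and $S'$. The fibre of $W_U$ is then $T^*Z_\lambda\times S\times\overline{S'}$, which is a dual pair.

\smallskip
\noindent\emph{Step 3. Gluing.} Fix $\mu\in\Lambda$ and work over a small punctured disc around it. The form $\alpha-\phi^*\alpha'$ is closed along the leaves and vanishes at $x$. Let $h$ be its leafwise primitive which vanishes on $\{w=0\}$, and write
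\[
\alpha-\phi^*\alpha'=\dd h+\theta .
\]
Then $\theta$ annihilates the leaves, so it takes values in $T^*Z$, and it vanishes at $x$. The section
\[
\iota(y)=(y,\phi(y),-\theta_y)
\]
of $\sss$ pulls $\theta_{\mathrm{can}}+\alpha-\alpha'$ back to $\dd h$. It thus makes $W_U$ a marked realization of $M$, with $\iota(x)=\sigma$ and $\ttt\iota=\phi$.

Over the full disc, take a marked realization $W_\mu$ of $M$, and set $\ttt=\phi\ttt_0$ and $\sigma=\iota(x)$. By Lemma \ref{lem:realization} c), $W_\mu$ and $W_U$ are isomorphic over the punctured disc, by a map preserving $\Omega$, $\sss$ and $\iota$. This map preserves $\sigma$. It also preserves $\ttt$, because on both sides $\ttt$ is constant along $(\ker\sss_*)^\Omega$ and equals $\phi$ on $\iota(M)$.

The discs can be taken disjoint, so there is no cocycle condition, and the pieces glue to a Morita equivalence. Theorem \ref{thm:rigidity} gives an isomorphism $\Phi$. It induces $\psi$, since $c\,\sss=c'\ttt$ on $W_U$.
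\end{proof}

\section{Normal coordinates along an eigenvalue}

Theorem \ref{thm:gluing} leaves us with a problem about a single Poisson structure. In this section $c:X\to Z$ is a submersion with fibres of dimension $2l$, and $\pi$ is a Poisson structure on $X$ tangent to the fibres. We assume that, outside a smooth hypersurface $D$, it is the inverse of a symplectic form $\omega$ on the fibres.

\begin{definition}\label{def:normal}
Functions $p_1,q_1,\dots,p_l,q_l$ are {\bf normal coordinates} at a point of $D$ if they are coordinates on the fibres, no $p_i$ vanishes, and
\begin{equation}\label{eq:normal}
\omega=\sum_{i=1}^l\dd\big(t^{-k_i}p_i\big)\wedge\dd q_i
\end{equation}
along the fibres. Here the $k_i\geqslant0$ are integers, $t$ is a defining function for $D$, and one of the following holds:
\begin{enumerate}[(1)]
\item {\bf bound case:} $t$ is a function on $Z$;
\item {\bf free case:} $t=q_1$, $k_1\geqslant1$, and $k_1>k_i$ for all $i>1$.
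\end{enumerate}
\end{definition}

The functions $t^{-k_i}p_i$ and $q_i$ are canonically conjugate. It follows that the nonzero brackets are
\begin{equation}\label{eq:brackets}
\{p_i,q_i\}=t^{k_i},\qquad\text{and, if $t=q_1$,}\qquad\{p_1,p_i\}=k_i\,t^{k_1-1}p_i\quad(i>1).
\end{equation}
In the free case, replace $\dd p_1$ by $\dd p_1+\sum_{i>1}k_it^{k_1-1-k_i}p_i\,\dd q_i$ in the coframe. This removes the second kind of bracket. So in both cases the matrix of $\pi$ has elementary divisors $t^{k_i}$, each taken twice.

\begin{lemma}\label{lem:normal}
Suppose that either $D$ is the preimage of a hypersurface in $Z$, or $D$ is transverse to the fibres and $\pi$ degenerates on the fibres along $D$. Then normal coordinates, of bound or free kind respectively, exist at the points of an open dense subset of $D$.
\end{lemma}
\begin{proof}
Openness is clear. For density we use induction on $l$, and we may move the base point off any proper analytic subset of $D$. Let $k$ be the order of vanishing of $\pi$ along $D$.

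\smallskip
\noindent\emph{Step 1. The bound case.} There is nothing to prove if $l=0$. Since $t$ is a Casimir function, $t^{-k}\pi$ is Poisson, and we may assume that it is nonzero at the base point. Weinstein's splitting theorem \cite{Weinstein} gives $X=\C^2\times X'$ and
\[
t^{-k}\pi=\partial_p\wedge\partial_q+\pi'.
\]
The map $c$ descends to $X'$. Apply the induction hypothesis to $t^k\pi'$, and translate $p$ so that it does not vanish.

\smallskip
\noindent\emph{Step 2. The free case, when $l=1$ or $k=0$.} If $l=1$, then $k\geqslant1$ and the field $t^{-k}\HH_t$ does not vanish. Choose a nonvanishing $p_1$ with $\{p_1,t\}=t^k$, and set $q_1=t$.

If $l>1$ and $k=0$, split off a symplectic plane as in Step 1. The degeneracy locus $D$ descends to $X'$, and induction applies. From now on, $l>1$ and $k\geqslant1$.

\smallskip
\noindent\emph{Step 3. An impossible configuration.} We claim that there is no defining function $t$ and function $q$ such that $\{t,q\}=t^a$ and both $\HH_t$ and $\HH_q$ are divisible by $t^a$.

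Otherwise $t^{-a}\HH_t$ and $t^{-a}\HH_q$ would span a plane field transverse to $D$. It is involutive, because $[\HH_t,\HH_q]=at^{a-1}\HH_t$. Its first integrals are the functions commuting with $t$ and $q$, so they are closed under the bracket. Their brackets vanish on $D$, since $k\geqslant1$, and every leaf of the plane field meets $D$. Hence these brackets vanish identically. But off $D$ they are the brackets of the symplectic complement of $(t,q)$, which has dimension $2l-2>0$. This proves the claim.

\smallskip
\noindent\emph{Step 4. A canonical pair.} For every defining function $t$, the field $\HH_t$ is divisible by $t^{k+1}$. If not, we could solve $\{t,q\}=t^k$ near a point of $D$ where $t^{-k}\HH_t\neq0$, contradicting Step 3.

Choose $g$ such that $\HH_g$ has order exactly $k$ along $D$. We have $\HH_{e^gt}=e^g(\HH_t+t\HH_g)$. Replacing $t$ by $e^gt$ if necessary, we may thus assume that $E=t^{-k-1}\HH_t$ is nonzero at the base point.

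Choose $q$ with $E(q)=1$, so that $\{t,q\}=t^{k+1}$, and set $V=t^{-k}\HH_q$. By Step 3, $V$ does not vanish identically on $D$, and we may assume that it is nonzero at the base point. For $P=-t^{-k}/k$ we have
\[
E=\HH_P,\qquad\{P,q\}=1,\qquad E(t)=V(q)=0,\qquad V(t)=-t .
\]
So $E$ and $V$ are independent, commute, and are tangent to $D$ and to the fibres.

\smallskip
\noindent\emph{Step 5. The induction.} Let $X'$ be the local leaf space of $\langle E,V\rangle$. Its functions are those commuting with $P$ and $q$, so it carries a Poisson structure. The map $c$ and the hypersurface $D$ descend to $X'$, and
\[
\omega=\dd P\wedge\dd q+\omega'
\]
off $D$. The Poisson structure of $X'$ vanishes on the image of $D$ and is fibrewise nondegenerate elsewhere. By induction $X'$ has normal coordinates of free kind, with defining function $t'=q_1$.

Set $q_l=q$, $k_l=k$ and $p_l=t'^kP$. Then $p_l$ is holomorphic and does not vanish. Moreover $E(p_l)=0$ and $V(p_l)=-(t'/t)^k\neq0$. We therefore obtain coordinates in which \eqref{eq:normal} holds, with $t'$ in place of $t$. Finally, the bracket $\{p_1,p_l\}=k\,t'^{k_1-1}p_l$ must be divisible by $t'^k$, and so $k_1>k_l$.
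\end{proof}

\section{The classification}

Let $\pi$ be a pencil of maximal rank $2l$ on a connected manifold $M$. The saturation of the image of $\pi$ is a foliation $\FF$ of $M\times\PP$, tangent to the slices $M\times\{\lambda\}$. Its singular set has codimension at least two, and so projects to a proper analytic subset of $M$. For $x$ outside this subset, the leaf space of $\FF$ near $\{x\}\times\PP$ is a family $Z$ over all of $\PP$. We call it the {\bf twistor space}.

The section $\sigma=c(x,\cdot)$ is the {\bf twistor line} of $x$. Its normal bundle $N$ is a quotient of $T_xM\otimes\OO$, so it is a sum of line bundles of nonnegative degree. The pair $(Z,\sigma)$ is the twistor form of the Kronecker web \cite{GZ93}.

The section $\pi^l$ of $\wedge^{2l}T\FF\otimes\OO(l)$ vanishes on a hypersurface. Remove a further proper analytic subset of $M$. Then this hypersurface is locally a disjoint union of graphs $D_\mu$ of holomorphic maps $M\to\PP$, the {\bf eigenvalues}, which we label by their values $\mu$ at $x$. We may also assume that each $D_\mu$ is either a union of leaves of $\FF$, or transverse to them. We call the eigenvalue {\bf bound} in the first case and {\bf free} in the second.

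Such a point $x$ is {\bf regular} if there are normal coordinates at $(x,\mu)$ for every eigenvalue $\mu$. By Lemma \ref{lem:normal}, the regular points form an open dense set. The positive exponents $k_i$ at $\mu$ form the {\bf Jordan type} of $\mu$. They are intrinsic, since they give the elementary divisors at $\mu$ of the matrix $\pi_\lambda(x)$.

\begin{definition}\label{def:datum}
A {\bf twistor datum} consists of:
\begin{enumerate}[i)]
\item a germ of family $Z\to\PP$ along a section $\sigma$, whose normal bundle $N$ is a sum of line bundles of nonnegative degree;
\item a finite set $\Lambda\subset\PP$, with a nonempty partition $k_1\geqslant k_2\geqslant\cdots$ for each $\mu\in\Lambda$;
\item a division of $\Lambda$ into bound and free points, with a germ of smooth hypersurface $Y_\mu\subset Z$ at $\sigma(\mu)$, transverse to $\sigma$, for each bound point.
\end{enumerate}
At a free point, the largest part of the partition must occur only once. An isomorphism of data is an isomorphism of families which preserves all of this.
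\end{definition}

A regular point has a twistor datum, with $Y_\mu=c(D_\mu)$. Let $d$ be the sum of all the parts of all the partitions. Counting the zeros of $\pi^l$ on $\{x\}\times\PP$ gives
\begin{equation}\label{eq:dimension}
l=d+\deg N,\qquad\dim M=2l+\operatorname{rank}N .
\end{equation}

\begin{theorem}\label{thm:classification}
Every isomorphism between the twistor data of two regular points is induced by an isomorphism of germs of pencils. Every twistor datum is that of a regular point.
\end{theorem}
\begin{proof}
We prove uniqueness in the first step, and construct models in the other three. Near each $\mu\in\Lambda$, fix a local coordinate $z$ on $\PP$ vanishing at $\mu$.

\smallskip
\noindent\emph{Step 1. Uniqueness.} Identify the two twistor spaces. By \eqref{eq:dimension}, the two pencils have the same $l$, and hence the same exponents $k_i$ at each $\mu$, zeros included. In the bound case we can use the same $t$ for both, since changing $t$ by a unit on $Z$ only rescales the $p_i$.

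We normalize the coordinates along the curve $\{x\}\times\PP$, by substitutions whose coefficients $a,b$ are functions of $z$. In the free case $t$ has a simple zero on this curve. The substitutions
\[
(t,\,p_1,\,p_i)\mapsto(bt,\ b^{k_1-1}p_1,\ b^{k_i}p_i),\qquad p_1\mapsto p_1+a
\]
preserve \eqref{eq:normal}, and we use them to arrange that $t=z$ and $p_1=1$ on the curve. For all other indices, and for every index in the bound case, the substitutions
\[
(p_i,q_i)\mapsto(bp_i,\ b^{-1}q_i+a)
\]
preserve \eqref{eq:normal}. We use them to arrange that $p_i=1$ and $q_i=0$ on the curve.

Matching $c$ and these coordinates gives a family of Poisson isomorphisms near $\mu$, as required in Theorem \ref{thm:gluing}. If $\Lambda$ is empty, add any point to it and use Darboux coordinates there. Theorem \ref{thm:gluing} now gives the isomorphism.

\smallskip
\noindent\emph{Step 2. A modified cotangent bundle.} Given a twistor datum, let $B$ be Kodaira's manifold of sections of $Z$. Set $Q=B\times\C^d$, with base point $o=(\sigma,0)$. Since $N$ is globally generated, evaluation defines a submersion $c:Q\times\PP\to Z$. Let $\GG$ be the foliation by its fibres, and set
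\[
A=T^*\GG\otimes\OO(-1).
\]
The kernel of $H^0(N)\otimes\OO\to N$ is $\OO(-1)^{\deg N}$. So on $\{o\}\times\PP$ we have
\[
A=\OO^{\deg N}\oplus\OO(-1)^d .
\]

Divide the coordinates of $\C^d$ into blocks $(y_0,\dots,y_{k-1})$, one for each part $k$ of each partition. Near $\mu$, let $q_i=\sum_jy_jz^j$ be the polynomial formed from the block of the $i$-th part at $\mu$. If $\mu$ is bound, let $t$ be the pullback of a defining function of $Y_\mu$. If $\mu$ is free, add $z$ to $q_1$ and set $t=q_1$. In both cases $t$ has a simple zero on $\{o\}\times\PP$.

Complete the $q_i$ to coordinates $q_1,\dots,q_l$ on the leaves of $\GG$ near $(o,\mu)$, and set $k_i=0$ for the new indices. Let $A'\supset A$ be the locally free sheaf which has basis $t^{-k_i}\dd q_i$ near each $(o,\mu)$, and equals $A$ away from the hypersurfaces $\{t=0\}$.

\smallskip
\noindent\emph{Step 3. The bundle $A'$ is trivial on $\{o\}\times\PP$.} On this line, $A'$ is the sum of $\OO^{\deg N}$ and one bundle $A_k$ for each block. The bundle $A_k$ is obtained from $\OO(-1)^k$ by adjoining the local section
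\[
z^{-k}(1,z,\dots,z^{k-1}).
\]
It has degree zero, so it suffices to show that $H^0(A_k(-1))=0$.

Identify $\OO(-2)$ with the canonical bundle of $\PP$. A section of $A_k(-1)$ is then a $k$-tuple of one-forms with poles only at $\mu$. Their polar parts are those of $g(z)z^{j-k}\dd z$, for $0\leqslant j<k$ and a single holomorphic germ $g$. All the residues must vanish, so $g$ is divisible by $z^k$. The forms are therefore holomorphic, and hence zero.

\smallskip
\noindent\emph{Step 4. The model.} By Step 3 and Grauert's base change theorem, $A'$ is the pullback of a vector bundle $M\to Q$, after shrinking $Q$. The total space of $A'$ is thus $M\times\PP$.

The total space of $A$ carries the canonical Poisson structure of the cotangent bundles of the leaves of $\GG$, with values in $\OO(1)$. In the fibre coordinates $p_i$ of $A'$, the tautological form is $\sum t^{-k_i}p_i\,\dd q_i$. So the symplectic form is \eqref{eq:normal}, and \eqref{eq:brackets} shows that the Poisson structure extends holomorphically to $M\times\PP$. It is therefore a pencil on $M$.

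At each $\mu$, the $p_i$ are nonzero linear functions on the fibre of $M$ over $o$. Choose $x$ in this fibre so that none of them vanishes. Then $x$ is regular, and it has the prescribed twistor datum.
\end{proof}

For a real-analytic pencil, call a point regular if it is regular for the complexification and has real normal coordinates at each real eigenvalue. Its twistor datum carries an antiholomorphic involution covering the conjugation of $\PP$.

\begin{proposition}\label{pro:real}
The regular points of a real-analytic pencil form an open dense set. Theorem \ref{thm:classification} holds for them, with twistor data and their isomorphisms taken compatibly with the involutions.
\end{proposition}
\begin{proof}
Each $D_\mu$ is parametrized by the complexification of $M$. In Lemma \ref{lem:normal} the base point is only moved off proper analytic subsets, and these are nowhere dense among the real points. At a real eigenvalue, all the functions in that proof can be taken real. At conjugate eigenvalues we use conjugate coordinates.

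In Theorem \ref{thm:gluing}, take $\Lambda$ invariant under conjugation. The properties of $\alpha$, $\alpha'$ and $(h,\theta)$ which we used are affine conditions, so these can be averaged with their conjugates. The realizations of Lemma \ref{lem:realization} a) are real, and the gluing maps are unique. Hence $W$ and $\Sigma$ inherit the involution, and $\Phi$ commutes with it.

Finally, the models inherit the involution if conjugate eigenvalues are given conjugate blocks of coordinates. The point $x$ can then be taken real.
\end{proof}

This completes the proof of Theorem A.

\subsection*{Two examples}

\begin{example}[The known cases]
If $\Lambda$ is empty, Theorem \ref{thm:classification} says that a Kronecker pencil is determined by its web \cite{GZ93,T00}.

If $Z=\PP$, the pencil is symplectic, and an eigenvalue is bound exactly when it is constant. We recover the classification of \cite{T94}, with its restriction on the largest Jordan block of a nonconstant eigenvalue.

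If every bound eigenvalue is constant, each $Y_\mu$ is a fibre of $Z$. The datum is then that of the product of a Kronecker pencil and a symplectic one, so the pencil is such a product. This is the product theorem of \cite{T11}. Conversely, in such a product every nonconstant eigenvalue is free.
\end{example}

\begin{example}[New moduli]\label{ex:hopf}
Let $F$ be a germ of function of one variable, with $F(0)=0$. Define $u(a,b)$ implicitly by $u=F(a+ub)$, so that $u$ solves the Hopf equation $u_b=uu_a$. On $\C^5$, with coordinates $(a,b,y,p,q)$, set
\[
\pi_\lambda=\big(\partial_b-\lambda\partial_a+u_a\,p\,\partial_p\big)\wedge\partial_y+(\lambda-u)\,\partial_p\wedge\partial_q .
\]
The Hopf equation says that the vector field in the first parenthesis preserves the second summand. So this is a pencil.

The origin is regular, and the Casimir function is $c=a+\lambda b$. Thus $Z$ is the total space of $\OO(1)$, and $\sigma$ is its zero section. There is one eigenvalue. It is bound, of Jordan type $(1)$, and its hypersurface is $\{\lambda=F(c)\}$.

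The $n$-th Taylor coefficient in $c$ of an automorphism of $(Z,\sigma)$ is a section of $\OO(1-n)$, so the only automorphisms are the scalings of $c$. Therefore $F$ and $G$ give isomorphic germs exactly when $G(c)=F(\epsilon c)$ for some $\epsilon\neq0$. All these pencils have the same web, and the same algebraic type at the origin.
\end{example}

\begin{remark}
The models are fibrewise linear on $M\to Q$. The coordinates of $Q$ thus commute for both brackets, and there are $l+\operatorname{rank}N$ of them. This recovers, at regular points, the local existence of complete families of functions in bi-involution; compare \cite{Kozlov}.
\end{remark}

\section{Singular points of symplectic pencils}

Suppose now that $\pi_1$ is nondegenerate, and let $x$ be an arbitrary point. The germ at $x$ is a product of germs which each have only one eigenvalue at the base point \cite{T94,BKM}. After a shift of $\lambda$, we may take this eigenvalue to be $0$.

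A {\bf pointed deformation} is a germ of family $X\to(\C,0)$ of Poisson manifolds of dimension $2l$, together with a section $\gamma$. Its {\bf order} is the order of vanishing at $0$ of the Pfaffian $\pi^l$ along $\gamma$. Isomorphisms are Poisson isomorphisms of families which preserve the sections. A pencil as above defines a pointed deformation of order $l$, namely the germ of $M\times\PP$ at $(x,0)$, with the constant section.

\begin{theorem}\label{thm:singular}
This construction is a bijection from isomorphism classes of germs of symplectic pencils of dimension $2l$, whose only eigenvalue at the base point is $0$, to isomorphism classes of pointed deformations of dimension $2l$ and order $l$.
\end{theorem}
\begin{proof}
Injectivity is Theorem \ref{thm:gluing}, with $\Lambda=\{0\}$ and $Z=U$.

For surjectivity, let $(X,\gamma)$ have order $l$. Over the ring $\C\{\lambda\}$, the skew matrix of $\pi$ along $\gamma$ is congruent to a sum of blocks $\lambda^{k_i}\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$, with $\sum k_i=l$. Let $\beta_\lambda$ be the constant pencil on $\C^{2l}$ which has a Jordan block of size $2k_i$ and eigenvalue $0$ for each $k_i>0$. It has the same elementary divisors. So we can choose coordinates on the fibres of $X$ in which $\gamma=0$ and $\pi_\lambda=\beta_\lambda$ at the origin.

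For small $\lambda\neq0$, Moser's argument with the radial homotopy gives Poisson isomorphisms
\[
(X_\lambda,0)\longrightarrow(\C^{2l},0,\beta_\lambda).
\]
They are holomorphic in $\lambda$, and their differential at the origin is the identity. Use them to glue $X$ to $\C^{2l}\times(\PP\setminus\{0\})$. We obtain a Poisson family over $\PP$, with a section whose normal bundle is trivial.

By Kodaira's theorem, evaluation identifies the germ of this family with $M\times\PP$, where $M$ is the manifold of sections. This gives a pencil on $M$. It is nondegenerate at the base point for $\lambda\neq0$, and its germ at $\lambda=0$ is $(X,\gamma)$.
\end{proof}

This is Theorem C.

\begin{remark}
The condition on the order is only a normalization. A pointed deformation of finite order $d>l$ satisfies it after multiplication by a symplectic vector space. If $d<l$, then at least $l-d$ of the $k_i$ vanish, and we can split off a symplectic factor instead. So every deformation of finite order becomes \emph{linear in its parameter}, after such an adjustment and a change of coordinates.
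\end{remark}

\section{Concurring Dirac structures}

We end with the setting of \cite{FMT}. Let $L$ and $R$ be holomorphic or real-analytic Dirac structures on $M$. Their rescaled {\bf cotangent products} are
\[
L_\lambda=\{u+\lambda v+\xi\ |\ u+\xi\in L,\ v+\xi\in R\},\qquad\lambda\neq0 .
\]
In particular $L_1=L\circledast R$. The structures $L$ and $R$ {\bf concur weakly} if $L_1$ is Dirac on an open dense set.

\begin{theorem}\label{thm:dirac}
Suppose that $L$ and $R$ concur weakly. Near each point of an open dense set, there is a submersion $\rho$ onto the germ of a pencil at a regular point, such that
\[
L_\lambda=\rho^!\,\mathrm{Gr}(\pi_0+\lambda\pi_1)\qquad\text{for all }\lambda\neq0 .
\]
The twistor datum of this pencil and $\dim M$ form a complete invariant of the germ of the family $(L_\lambda)$.
\end{theorem}
\begin{proof}
Restrict to the open dense set where $L\cap TM$, $R\cap TM$ and their sum $K$ have locally constant rank. There each $L_\lambda$ is a Lagrangian subbundle, with $L_\lambda\cap TM=K$.

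Evaluated on sections of the form $u+\lambda v+\xi$, the Courant tensor of $L_\lambda$ is a quadratic polynomial in $\lambda$; compare \cite[Proposition 2]{FMT}. Its constant and quadratic coefficients are the Courant tensors of $L$ and $R$, which vanish. It also vanishes at $\lambda=1$. So every $L_\lambda$ is Dirac.

It follows that $K$ is involutive. By Libermann's theorem \cite[Proposition 5]{FMT}, $L_\lambda$ is the pullback of a Poisson structure $\pi_\lambda$ under the projection $\rho$ to the local leaf space of $K$. For $\xi,\eta\in K^\circ$ we have $\pi_\lambda(\xi,\eta)=\eta(u)+\lambda\eta(v)$, so the $\pi_\lambda$ form a pencil. Now restrict to the preimage of its regular points.

An isomorphism between two families $(L_\lambda)$ preserves $K$, so it descends to an isomorphism of pencils. Conversely, an isomorphism of pencils lifts when the fibres of $\rho$ have the same dimension. We conclude by Theorem \ref{thm:classification} and Proposition \ref{pro:real}.
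\end{proof}

This is Theorem D. It classifies the family of cotangent products. That family determines the pair $(L,R)$ when both structures are Poisson, but not in general: if $R=TM$, then $L_\lambda=TM$ for every $L$.

\end{document}
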